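# Treedepth Is as Easy to Approximate as Vertex Separators, with Applications to Polynomial-Space Algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reduce approximating treedepth to approximating sparsest vertex cuts, losing only a constant factor. This gives a constant-factor approximation of treedepth in time $2^{O(\mathrm{tw})}n^{O(1)}$ and polynomial space; it was open whether time $2^{o(\mathrm{td}^2)}n^{O(1)}$ suffices. In polynomial time we obtain ratio $O(\sqrt{\log \mathrm{tw}})$ on all graphs, and a constant ratio on minor-free graphs, even with vertex weights. We also show how to evaluate exterior products along an elimination forest in polynomial space. Together these results solve Hamiltonian Cycle, Steiner Tree, Connected Dominating Set and related problems deterministically in time $2^{O(\mathrm{td})}n^{O(1)}$ and polynomial space, with no decomposition supplied. As a corollary we answer two questions of Fomin, Golovach, Inamdar and Saurabh on geometric intersection graphs.

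## 1. Introduction

An *elimination forest* of a graph $G$ is a rooted forest on $V(G)$ in which the ends of every edge are an ancestor and a descendant. The *treedepth* $\tau=\mathrm{td}(G)$ is the least depth of such a forest, counted in vertices. With positive vertex weights, depth is the largest weight of a root-to-leaf path, and its minimum is the *weighted treedepth* [12]. We write $n=|V(G)|$, and $\mathrm{tw}$ for the treewidth, so $\mathrm{tw}<\tau$.

Many problems can be solved in time $2^{O(D)}n^{O(1)}$ and polynomial space when an elimination forest of depth $D$ is given [3, 14, 16, 21]. Fomin, Golovach, Inamdar and Saurabh [12] used this to obtain subexponential polynomial-space algorithms on geometric graphs. The approach has had two gaps: no comparably fast way to find the forest was known, and the algorithms for connectivity problems were randomized. We close both.

### Finding the forest

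Treedepth can be computed in time $2^{O(\tau\cdot \mathrm{tw})}n$ [23], or in time $2^{O(\tau^2)}n^{O(1)}$ and polynomial space [20]. Whether a constant-factor approximation is possible in time $2^{o(\tau^2)}n^{O(1)}$ is described in [3] as a major open question.

The polynomial-time approximation ratios known to us are:

- $O(\log n\sqrt{\log \mathrm{tw}})$, from [6, 11];
- $O(\mathrm{tw}\log^{3/2}\mathrm{tw})$, by Czerwiński, Nadara and Pilipczuk [9];
- $O(\log n)$, by Anand [1];
- $O(\sqrt{\log n})$ for vertex-weighted trees, by Dereniowski, Kosowski, Uznański and Zou [10].

Treedepth is NP-hard on planar graphs [17], and NP-hard to approximate within $1.0003$ in general [7].

**Theorem 1.** An elimination forest whose depth is within the following factors of optimal can be computed:

- **(a)** $O(1)$, deterministically, in time $2^{O(\mathrm{tw})}n^{O(1)}$ and polynomial space;
- **(b)** $O(\sqrt{\log(\mathrm{tw}+2)})$, in polynomial time;
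- **(c)** for weighted treedepth, in polynomial time: $O(\sqrt{\log n})$ on all graphs, and $O(1)$ on every class excluding a fixed minor.

Parts (b) and (c) call the separator algorithms of Feige, Hajiaghayi and Lee [11], and (b) matches their ratio for treewidth. Our reduction itself is deterministic.

With slightly more time, the ratio can be made arbitrarily close to one.

**Theorem 2.** For $0<\varepsilon\le1$, an elimination forest of depth at most $(1+\varepsilon)\tau$ can be computed deterministically in time $2^{O(\tau\log\tau+\tau/\varepsilon)}n^{O(1)}$ and polynomial space.

### Removing the randomness

The known single-exponential polynomial-space algorithms for connectivity problems on elimination forests are randomized [3, 14, 16, 21]. For Hamiltonian Cycle, deterministic polynomial-space algorithms were known with time $(4k)^Dn^{O(1)}$ on decompositions of width $k$ and depth $D$ [2], and with time $2^{O(\sqrt n)}$ on minor-free graphs [22].

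**Theorem 3.** Given only the graph, the following problems can be solved deterministically in time $2^{O(\tau)}n^{O(1)}$ and polynomial space: Hamiltonian Cycle, Hamiltonian Path, Cycle Cover, Steiner Tree, Connected Dominating Set, Connected Vertex Cover, Feedback Vertex Set, and (Connected) Odd Cycle Transversal. Hamiltonian cycles, and Steiner trees of each size, can be counted within the same bounds.

The single-exponential dependence is necessary in general. An effective $2^{o(\tau)}n^{O(1)}$ bound for Connected Vertex Cover would imply FPT = W[1], by [18, Theorem 12.1] and the fact that a vertex cover of size $k$ gives $\tau\le k+1$.

Fomin et al. [12] left Connected Dominating Set open and raised the derandomization of their connectivity algorithms. We settle both.

**Theorem 4.** Fix $d\ge2$. On intersection graphs of $n$ similarly sized fat objects in $\mathbb R^d$, the following can be solved deterministically in time $2^{O(n^{1-1/d})}$ and polynomial space: Connected Dominating Set, Steiner Tree, Connected Vertex Cover, Feedback Vertex Set, and (Connected) Odd Cycle Transversal. No geometric representation is needed. Given a representation, the same holds for Cycle Cover and Hamiltonian Cycle.

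Our constants are large and not optimized. In particular, we do not match the base $4$ of Kratsch's randomized algorithm for a given forest [16]. Computing treedepth exactly in time $2^{o(\tau^2)}n^{O(1)}$ remains open.

### Conventions

A vertex counts as its own ancestor and descendant. For a forest $T$, we write $u\preceq v$ if $u$ is an ancestor of $v$. We let $V_u$ be the set of descendants of $u$, and $G_u=G[V_u]$.

We use two standard facts about an elimination forest of $G$. First, every neighbour of $V_u$ outside $V_u$ is a proper ancestor of $u$. Second, every connected vertex set contains a vertex, its *top*, that is an ancestor of the whole set.

## 2. From separators to treedepth

A *cut* of a graph $H$ is a partition $(A,S,B)$ of $V(H)$ with no edge between $A$ and $B$. Parts may be empty. Its *expansion* with respect to a set $P$ of terminals is

$$\frac{|S|}{\min\{|P\cap(A\cup S)|,\ |P\cap(B\cup S)|\}},$$

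taken to be infinite if the denominator is zero.

For an integer $\alpha\ge1$, an *$\alpha$-tester for $G$* takes an induced subgraph $H$ and a nonempty set $P\subseteq V(H)$. It either returns a cut of expansion at most $1/4$, or correctly reports that every cut has expansion greater than $1/(4\alpha)$.

**Theorem 5 (the reduction).** Given oracle access to an $\alpha$-tester for $G$, one can compute an elimination forest of depth $O(\alpha\tau)$ in deterministic polynomial time.

As in [15, 20], we repeatedly improve a given decomposition.

**Proposition 6.** Given an $\alpha$-tester and an elimination forest $T$ of depth $D$, one can compute in polynomial time an elimination forest of depth at most

$$\tfrac{79}{80}D+5\cdot10^6\alpha\tau+2 .$$

Theorem 5 follows by starting with a path on all vertices and applying Proposition 6 until the depth stops decreasing. This takes at most $n$ rounds, and at the end $D\le80(5\cdot10^6\alpha\tau+2)$.

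We now fix $T$ and prove the proposition. A *segment* is a downward path in $T$, identified with its vertex set. There are at most $n^2$ segments.

The plan is to partition $T$ into segments and to delete a small separator just before each segment. A vertex below the segment then no longer pays for the part of the segment from which it has been separated. Balanced separators suffice for some segments. For the others, a linear program decides which vertices to cut off. The same program also determines the partition.

### 2.1 Split and linked segments

The first lemma is the usual peeling argument for balanced separators [19].

**Lemma 7.** Let $H$ be an induced subgraph of $G$, and let $P\subseteq V(H)$ have size $p\ge1$. Using an $\alpha$-tester, one can obtain one of the following outcomes in polynomial time.

- **Split:** a set $S$ such that $|S|\le p/4$, and $|S|+|P\cap K|\le\frac{77}{80}p$ for every component $K$ of $H-S$.
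- **Linked:** a guarantee that for every set $Z$ with $|Z|\le p/(80\alpha)$, some component of $H-Z$ contains at least $\frac9{10}p$ vertices of $P$.

*Proof.* Start with $H'=H$ and $S=\emptyset$. While $H'$ has more than $\frac{19}{20}p$ terminals, call the tester on $H'$ and its terminals. If it returns a cut $(A,S',B)$, name the sides so that $|P\cap A|\le|P\cap B|$. Add $S'$ to $S$ and replace $H'$ by $H'[B]$. Each such step removes at least $\max\{1,4|S'|\}$ terminals from $H'$.

Suppose the loop finishes, having removed $r\ge p/20$ terminals. Then $|S|\le r/4\le p/4$. A component $K$ of $H-S$ lies either in a discarded side $A$ or in the final $H'$. In the first case $|S|+|P\cap K|\le p/4+p/2$. In the second case $|S|+|P\cap K|\le p-\frac34r\le\frac{77}{80}p$. This is the split outcome.

Otherwise the tester reports that every cut of some $H'$ has expansion greater than $1/(4\alpha)$. We then declare the linked outcome. Suppose a set $Z$ violates it, and put $Z'=Z\cap V(H')$. Every component of $H'-Z'$ has fewer than $\frac9{10}p$ terminals.

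If one component has at least $p/20$ terminals, let $A$ be that component. If none does, add components to $A$ until $A\cup Z'$ has at least $p/20$ terminals; then $A$ has fewer than $p/10$. In both cases let $B$ be the union of the other components. Both $A\cup Z'$ and $B\cup Z'$ have at least $p/20$ terminals. So $(A,Z',B)$ has expansion at most $20|Z|/p\le1/(4\alpha)$, a contradiction. ∎

For every segment $P$, with top $u$, apply Lemma 7 to $(G_u,P)$. Call $P$ *split* or *linked* according to the outcome. We say that a vertex $y$ is *below* $P$ if every vertex of $P$ is an ancestor of $y$.

### 2.2 The linear program

All variables are nonnegative. They are:

- a number $\beta$;
- a *mass* $m(u)$ for each vertex $u$;
- a *penalty* $b(x,y)$ for each pair $x\preceq y$;
- a *length* $\lambda_P(v)$ for each linked segment $P$, with top $u$, and each $v\in V_u$.

Write $b(P,y)=\sum_{x\in P}b(x,y)$. We minimize $\beta$ subject to four families of constraints.

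**(L1)** Every root has mass $0$, and for every vertex $u$,
$$\sum_{c\text{ child of }u}m(c)\le m(u)+1 .$$

**(L2)** For every vertex $y$,
$$\sum_{x\preceq y}b(x,y)\le\beta .$$

**(L3)** For every linked segment $P$ with top $u$,
$$\sum_{v\in V_u}\lambda_P(v)\le\frac{|P|}{10}+\frac{m(u)+|P|}{12500}.$$

**(L4)** For every linked segment $P$ with top $u$, every $y$ below $P$, and every path $Q$ in $G_u$ from a vertex of $P$ to $y$,
$$\sum_{v\in Q}\lambda_P(v)+\frac{2\,b(P,y)}{|P|}\ge1 .$$

There are polynomially many variables, and a violated constraint (L4) can be found by shortest-path computations. So the program can be solved in polynomial time.

**Lemma 8.** The program has a feasible solution with $\beta=10^6\alpha\tau$.

*Proof.* Let $R$ be an elimination forest of depth $\tau$, and put $q=10^6\alpha$. Process $T$ from the roots down, letting each vertex cast at most one vote by the following rule.

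> A vertex $x$ votes for its highest $R$-ancestor that has received fewer than $q$ votes from the proper $T$-ancestors of $x$. If there is no such vertex, $x$ abstains.

Thus no vertex receives more than $q$ votes from any one root-to-leaf path of $T$.

Let $m(u)$ be the number of proper $T$-ancestors of $u$ that vote for a vertex of $V_u$. The sets $V_c$ for the children $c$ of $u$ are disjoint subsets of $V_u$. The only additional voter counted for them is $u$. Hence (L1) holds.

For $x\preceq y$, put $b(x,y)=1$ if $x$ votes for an $R$-ancestor of $y$, and $b(x,y)=0$ otherwise. Since $y$ has at most $\tau$ ancestors in $R$, (L2) holds with $\beta=q\tau$.

Now let $P$ be a linked segment with top $u$ and bottom $u'$. Let $Z$ be the set of vertices of $V_u$ that receive $q$ votes from the $T$-ancestors of $u'$. These ancestors cast at most $m(u)+|P|$ votes into $V_u$. Therefore

$$80\alpha|Z|\le\frac{80\alpha}{q}\bigl(m(u)+|P|\bigr)=\frac{m(u)+|P|}{12500}.\tag{1}$$

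If $|Z|>|P|/(80\alpha)$, let $\lambda_P$ be the indicator of $P$. Then (L3) follows from (1), and (L4) is immediate.

Otherwise, since $P$ is linked, some component $K$ of $G_u-Z$ contains at least $\frac9{10}|P|$ vertices of $P$. Let $\lambda_P$ be the indicator of $Z\cup(P\setminus K)$. Again (L3) follows from (1).

For (L4), we need only consider a path $Q$ on which $\lambda_P$ vanishes. Such a path starts in $K$ and avoids $Z$, so its end $y$ lies in $K$. Let $z$ be the top of $K$ in $R$, and take any $x\in P\cap K$. The vertex $z$ is an $R$-ancestor of both $x$ and $y$. Since $z\notin Z$, it has fewer than $q$ votes from the proper $T$-ancestors of $x$. So $x$ votes for $z$ or for an $R$-ancestor of $z$, and $b(x,y)=1$. Thus $b(P,y)\ge\frac9{10}|P|$, which gives (L4). ∎

### 2.3 Rounding

Fix an optimal solution of the program. By Lemma 8, $\beta\le10^6\alpha\tau$.

**The partition.** At every non-leaf vertex, choose a child of maximum mass and call it *heavy*. Repeatedly take an uncovered vertex $u$ whose proper ancestors are all covered. Starting at $u$, follow heavy children until the segment has

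$$\max\{1,\lceil m(u)/250\rceil\}$$

vertices, or until it reaches a leaf. Call the segment *full* if it attains the displayed size. This partitions $V(G)$ into segments.

**The separators.** For each segment $P$ of the partition, with top $u$, we choose a set $S_P\subseteq V_u$ with $|S_P|\le|P|/4$.

If $P$ is split, take the set from Lemma 7. If $P$ is linked and not full, take $S_P=\emptyset$.

Suppose $P$ is linked and full. Then $m(u)\le250|P|$, so (L3) gives $\sum_v\lambda_P(v)\le|P|/8$. Put

$$Y_P=\{y\text{ below }P:\ b(P,y)\le|P|/4\}.$$

By (L4), every $P$–$Y_P$ path in $G_u$ has $\lambda_P$-length at least $1/2$. Hence at most $|P|/4$ such paths can be pairwise vertex-disjoint. By Menger's theorem, we can compute a set $S_P$ of at most $|P|/4$ vertices that meets all of them.

**The new forest.** Go through the segments in order of nondecreasing depth of their tops. For each segment $P$, list $S_P$ and then $P$, skipping vertices already listed. This orders $V(G)$. Form $T'$ by making the earliest vertex of each component a root, deleting it, and recursing. Then $T'$ is an elimination forest.

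For a segment $P$ with top $u\preceq y$, let $K_P(y)$ be the component of $G_u-S_P$ containing $y$, taken to be empty if $y\in S_P$. Define

$$c_P(y)=|S_P|+|P\cap K_P(y)|\le\tfrac54|P| .$$

**Lemma 9.** The depth of $y$ in $T'$ is at most $\sum_Pc_P(y)$, summed over the segments of the partition that meet the root path of $y$ in $T$.

*Proof.* Let $v$ be a $T'$-ancestor of $y$, listed during the turn of a segment $P$ with top $u$. By the construction of $T'$, some $v$–$y$ path in $G$ uses no vertex earlier than $v$.

This path starts in $V_u$. All proper $T$-ancestors of $u$ are earlier than $v$, so the path stays in $V_u$. Thus $u\preceq y$. If $v\notin S_P$, then $v\in P$ and all of $S_P$ is earlier than $v$, so $v\in P\cap K_P(y)$. ∎

*Proof of Proposition 6.* Fix $y$. Let $P_1,\dots,P_k$ be the segments met by its root path in $T$, in order, with tops $u_1,\dots,u_k$. Let $j_i$ be the number of vertices of $P_i$ on this path, so $\sum_i j_i\le D$. Call an index $i<k$ *early* if $j_i<|P_i|$.

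We first show that the early segments are short in total. By (L1), for every $i<k$,

$$m(u_{i+1})\le m(u_i)+j_i .$$

If $i$ is early, then $u_{i+1}$ has a heavy sibling, so

$$m(u_{i+1})\le\tfrac12\bigl(m(u_i)+j_i\bigr)\le m(u_i)+j_i-\tfrac12m(u_i).$$

Since $m(u_1)=0$ and $m(u_k)\ge0$, summing gives

$$\sum_{i\text{ early}}m(u_i)\le2D\qquad\text{and}\qquad m(u_k)\le D.$$

An early segment has at least two vertices. Hence $m(u_i)>250$ and $|P_i|\le2m(u_i)/250$. Also $|P_k|\le D/250+1$. So the early segments and $P_k$ have total size at most $D/50+1$. They contribute at most $D/40+2$ to the sum in Lemma 9.

Every remaining segment $P_i$ lies entirely on the root path of $y$ and does not end in a leaf. It is therefore full, and $y$ is below it. There are three cases.

1. If $P_i$ is split, then $c_{P_i}(y)\le\frac{77}{80}|P_i|$.
2. If $P_i$ is linked and $y\in Y_{P_i}$, then $c_{P_i}(y)=|S_{P_i}|\le|P_i|/4$.
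3. If $P_i$ is linked and $y\notin Y_{P_i}$, then $c_{P_i}(y)\le\frac54|P_i|<5\,b(P_i,y)$.

The first two cases contribute at most $\frac{77}{80}D$ in total. The third contributes at most $5\beta$, by (L2) and the disjointness of the segments. The depth of $y$ in $T'$ is therefore at most $\frac{79}{80}D+5\beta+2$. ∎

### 2.4 Proof of Theorem 1

It remains to supply testers. We use two published results.

**(F1)** A tree decomposition of width at most $4\,\mathrm{tw}+4$ can be computed deterministically in time $2^{O(\mathrm{tw})}n^{O(1)}$ and polynomial space. This is the Robertson–Seymour algorithm [8, §7.6]; the space bound is noted in [12].

**(F2)** [11, §6] Given vertex weights $\pi_1,\pi_2$, a cut $(A,S,B)$ minimizing
$$\frac{\pi_1(S)}{\pi_2(A\cup S)\,\pi_2(B\cup S)}$$
can be approximated in polynomial time within $O(\sqrt{\log(k+1)})$, where $k$ is the size of the support of $\pi_2$. The factor is $O(1)$ on graphs excluding a fixed minor. Also, a tree decomposition of width $O(\mathrm{tw}\sqrt{\log(\mathrm{tw}+2)})$ can be computed in polynomial time.

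The larger factor in this denominator lies between $\pi_2(V)/2$ and $\pi_2(V)$. So (F2) also approximates minimum expansion, at the cost of a further factor of two.

Suppose we have a tree decomposition of $G$ of width $t$. A query $(H,P)$ with $|P|\ge12(t+1)$ is then easy to answer. Some bag gives a cut $(A,S,B)$ of $H$ with $|S|\le t+1$ and at most $\frac23|P|$ terminals in each of $A$ and $B$ [8, §7.6]. Its expansion is at most $3(t+1)/|P|\le1/4$.

**(a)** Take the decomposition from (F1). When $|P|<12(t+1)$, enumerate the $3^{|P|}$ ways of distributing $P$ among $A,S,B$, and solve a minimum vertex cut problem for each. This finds the minimum expansion exactly. We obtain a $1$-tester running in time $2^{O(\mathrm{tw})}n^{O(1)}$ and polynomial space, and Theorem 5 applies.

**(b)** Take the decomposition from (F2). When $|P|<12(t+1)$, apply (F2) with $\pi_1=1$ and $\pi_2$ the indicator of $P$. This is an $O(\sqrt{\log(\mathrm{tw}+2)})$-tester.

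**(c)** Replace each weight $w(v)$ by $\lceil n\,w(v)/w_{\max}\rceil$. Weighted treedepth is at least $w_{\max}$, so this loses a factor of at most two. Now form $G^*$ by replacing each vertex $v$ with a clique of $w(v)$ twins.

The treedepth of $G^*$ equals the weighted treedepth of $G$. In one direction, replace each vertex of a forest by a path of its copies. In the other, the copies of $v$ lie on one root path of any elimination forest of $G^*$. Keeping only the deepest copy of each vertex gives an elimination forest of $G$ whose weighted depth is at most the original depth.

We need a tester for $G^*$. Consider a cut $(A,S,B)$ of an induced subgraph, with expansion below $1$. If a vertex of $S$ has a twin in $A$ or $B$, move it to that side. The result is still a cut. The numerator drops by one and the denominator by at most one, so the expansion does not increase.

It therefore suffices to search among cuts that keep twins together. These are cuts of an induced subgraph of $G$, with $\pi_1$ counting copies and $\pi_2$ counting terminal copies. Applying (F2) to that subgraph gives the required testers. ∎

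## 3. Exterior products in polynomial space

We work in an exterior algebra over $\mathbb Z[z_1,z_2]$. Its generators are linearly ordered and satisfy $\theta\theta'=-\theta'\theta$ and $\theta^2=0$. For a set $S$ of generators, $[S]f$ denotes the coefficient in $f$ of their ordered product. An element is *even* if all its monomials have even degree in the generators. Even elements commute.

A *system* of size $N$ has at most $N$ *variables* and at most $N$ *factors*. Each variable is either a bit or a generator. Each factor has a set of variables, called its *scope*. For every assignment to the bits in its scope, the factor is an even element in the generators of its scope. We assume that any requested coefficient of a factor can be written out, as a dense polynomial in $z_1,z_2$, in time $N^{O(1)}$.

With $\Theta$ the set of all generators, the *value* of the system is

$$\sum_{\text{assignments to the bits}}[\Theta]\prod_{\text{factors }f}f .$$

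Its *interaction graph* $\Gamma$ has the variables as vertices and joins two variables when they share a scope.

**Theorem 10.** The value can be computed deterministically in time $2^{O(\mathrm{td}(\Gamma))}N^{O(1)}$ and space $N^{O(1)}$.

The proof adapts the halving recursion of Gurevich and Shelah [13]. Each generator is used only once, so we can split the forest at the median place of use. We follow the path toward that place only far enough to pay for the split.

*Proof.* By Theorem 1(a), compute an elimination forest of $\Gamma$ of depth $O(\mathrm{td}(\Gamma))$. Every scope is a clique, so it lies on a root path. Attach each factor as a leaf below the deepest variable of its scope, or as an isolated node if its scope is empty. Add factors equal to $1$ so that every leaf is a factor. Let the resulting forest have $M$ nodes and depth $D$. Fix a preorder, and put $\ell=\max\{4,\lceil\log_2M\rceil\}$.

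For a node set $U$, let $\Theta(U)$ be the set of generators in it. A subproblem consists of a set $U$ closed under taking descendants, a set $S$ of generators outside $U$, and an assignment to the bits that are ancestors of nodes of $U$ but lie outside $U$. Suppressing this assignment, define

$$F(U,S)=\sum_{\text{assignments to the bits in }U}[S\cup\Theta(U)]\prod_{f\in U}f .$$

We want $F(U,\emptyset)$ when $U$ is the whole forest. In the base cases $U$ is empty or a single leaf, and $F$ is computed directly.

The generators of a descendant-closed set occur only in its own factors. So for disjoint descendant-closed sets $U',U''$,

$$F(U'\cup U'',S)=\sum_{S=S'\sqcup S''}\pm F(U',S')\,F(U'',S''),\tag{2}$$

where the sign is that of merging the ordered sets $S'\cup\Theta(U')$ and $S''\cup\Theta(U'')$.

Let $h$ be the depth of the forest induced by $U$, and let $s=|S|$. The *$t$-frontier* of $U$ consists of its nodes at depth $t+1$ and its leaves at depth at most $t$. The subtrees $V_w$ of the frontier nodes $w$ partition the factors of $U$. Each of them is a single leaf or has depth at most $h-t$. For $w\in U$, write $P_w$ for the set of proper ancestors of $w$ within $U$.

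**Case $s<\ell$.** Use dynamic programming above the $\ell$-frontier. For every node $v$ on or above it, tabulate $F(V_v,S')$ for all $S'\subseteq S\cup\Theta(P_v)$ and all assignments to the bits of $P_v$. A table has at most $2^{2\ell}$ entries.

Fill the frontier tables by recursion, using at most $2^{3\ell}$ calls. At a higher node $v$, combine the tables of its children one at a time by (2). Then sum over both values of $v$ if it is a bit, or require its use if it is a generator. Finally, combine the tables of the roots by (2). Apart from the recursive calls, this takes polynomial time and space.

**Case $s\ge\ell$.** Put $t=\lfloor s/4\rfloor\ge s/8$. For a $t$-frontier node $w$, let $U_1$ and $U_2$ be the nodes of $U\setminus(P_w\cup V_w)$ that come before and after $w$ in preorder. Both sets are descendant-closed. We claim that

$$F(U,S)=\sum_w\ \sum_{\text{bits of }P_w}\ \sum_{S_1,S_0,S_2}\pm F(U_1,S_1)\,F(V_w,S_0)\,F(U_2,S_2),\tag{3}$$

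with signs as in (2). Here $(S_1,S_0,S_2)$ ranges over the partitions of $S\cup\Theta(P_w)$ satisfying

$$|S\cap S_1|\le s/2<|S\cap(S_1\cup S_0)| .$$

To prove (3), expand the product defining $F(U,S)$ by choosing a monomial from each factor. A contributing choice uses each generator of $S$ at exactly one leaf. Scanning the frontier subtrees in order, there is a unique $w$ at which the number of generators of $S$ used so far first exceeds $s/2$. Thus (3) counts every choice exactly once, with its correct sign.

Evaluate (3) one term at a time. This makes at most $3M\cdot3^{s+t}\le2^{4s}$ calls. In these calls $|S_1|,|S_2|\le s/2+t\le3s/4$ and $|S_0|\le s+t$.

**Analysis.** Give a subproblem the potential $\Phi=s+3h$, and put $r=\max\{s,\ell\}$. A call makes at most $2^{4r}$ further calls. Each of these is a base case or has potential at most $\Phi-r/4$:

- In the first case, the potential drops by at least $3\ell-\ell$.
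- In the second case, it drops by at least $s/4$ for $U_1$ and $U_2$, and by at least $3t-t\ge s/4$ for $V_w$.

By induction, the recursion tree has at most $2^{4\ell+1+20\Phi}$ nodes, because

$$1+2^{4r}\max\{1,\ 2^{4\ell+1+20\Phi-5r}\}\le2^{4\ell+1+20\Phi}.$$

Initially $\Phi=3D$, so the running time is $2^{O(D)}N^{O(1)}$. The recursion depth is $O(D)$, and each active call stores polynomially many values. Each value is a sum of $2^{N^{O(1)}}$ signed products of at most $M$ input coefficients, so it has polynomial size. The total space is polynomial. ∎

## 4. The approximation scheme

*Proof of Theorem 2.* We may assume $\varepsilon\ge1/(n+1)$, since this value already forces an optimal answer. Put $k=\lceil1/\varepsilon\rceil$. By Theorem 1(a), compute an elimination forest $T$ of depth $D=O(\tau)$.

**A structured near-optimal forest.** Let $R$ be an optimal forest. Define a forest $R'$ by applying the following procedure to each component $C$ of $G$.

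1. Let $x$ be the top of $C$ in $T$.
2. Up to $k$ times, while $x$ is present, delete the $R$-top of the current component containing $x$.
3. Delete $x$ if it is still present.
4. Recurse on every remaining component of $C$.

In $R'$, each deleted vertex is the root of the component from which it was deleted. The vertices deleted in steps 2 and 3 form a downward path $Q_x$ of $R'$. It has at most $k+1$ vertices, all of them $T$-descendants of $x$. If its first vertex has a parent in $R'$, that parent lies on $Q_{x'}$ for a proper $T$-ancestor $x'$ of $x$.

Fix a vertex $y$. Every $R'$-ancestor of $y$ deleted in step 2 is an $R$-ancestor of $y$, so there are at most $\tau$ of these. Every ancestor $x$ deleted in step 3 is preceded by $k$ of them on its own path $Q_x$. Hence $R'$ has depth at most $(1+1/k)\tau$.

**Searching for it.** Give each vertex $x$ the *slots* $(x,1),\dots,(x,k+1)$. A *plan* assigns two things to each $x$:

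- a pointer $p(x)$, which is either null or a slot of a proper $T$-ancestor of $x$;
- a position $s(x)$, which is a slot of a $T$-ancestor of $x$.

A plan makes the slots into a forest, in which $(x,i+1)$ has parent $(x,i)$ and $(x,1)$ has parent $p(x)$. The plan is *$h$-valid* if $s$ is injective, every position has depth at most $h$, and adjacent vertices of $G$ have positions that are an ancestor and a descendant.

Restricting the ancestor order to the occupied slots turns an $h$-valid plan into an elimination forest of depth at most $h$. Conversely, placing each $Q_x$ in the slots of $x$ turns $R'$ into an $h$-valid plan with $h\le(1+\varepsilon)\tau$.

We count $h$-valid plans by Theorem 10. Encode $p(x)$ and $s(x)$ by $O(\log(2Dk))$ bits. One $0/1$-valued factor for $x$ checks the encoding, the depth of $s(x)$, and the edges from $x$ to its $T$-ancestors. It reads only bits of $T$-ancestors of $x$.

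To enforce injectivity, give each slot $\sigma$ two consecutive generators, and let $e_\sigma$ be their product. Include a factor $e_{s(x)}$ for each vertex $x$, and a factor $1+e_\sigma$ for each slot $\sigma$. The coefficient $[\Theta]$ of their product is $1$ if $s$ is injective, and $0$ otherwise.

Every scope consists of variables belonging to one root path of $T$. So the interaction graph has treedepth $O(D(\log D+k))$, which gives the claimed running time. Find the least $h$ with a positive count, and recover a plan by fixing its bits one at a time. ∎

## 5. Connectivity problems

We use the determinant method of Bodlaender, Cygan, Kratsch and Nederlof [5], written in exterior algebra (compare [24]). For each element $v$ of a set $W$, take consecutive generators $\bar\theta_v,\theta_v$. For any matrix $J$ indexed by $W$,

$$\prod_{u\in W}\Bigl(\bar\theta_u\sum_{v\in W}J_{uv}\theta_v\Bigr)=\det J\cdot\prod_{u\in W}\bar\theta_u\theta_u .\tag{4}$$

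**Lemma 11 (reachability factors).** Consider a digraph on $W$ and a set $W_0\subseteq W$ of *roots*. The coefficient of $\prod_{v\in W}\bar\theta_v\theta_v$ in

$$\prod_{v\in W_0}\bar\theta_v\theta_v\ \prod_{\text{arcs }uv}\bigl(1+\bar\theta_u(\theta_u-\theta_v)\bigr)$$

is the number of ways to choose one outgoing arc at every non-root without creating a cycle. It is positive exactly when every vertex can reach a root.

*Proof.* Each $\bar\theta_u$ must be used exactly once. So a contributing term chooses one outgoing arc at each non-root and none at the roots. Let $A$ be the adjacency matrix of the chosen arcs. By (4), the term contributes $\det(I-A)$. If there is no cycle, then $A$ is nilpotent and the determinant is $1$. If there is a cycle, the corresponding rows of $I-A$ sum to zero and the determinant is $0$. ∎

### 5.1 Proof of Theorem 3

In each system below, every vertex owns $O(1)$ variables, and every factor involves the variables of one vertex or of two adjacent vertices. Hence $\mathrm{td}(\Gamma)=O(\tau)$, and Theorem 10 gives the claimed bounds.

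**Cycles and paths.** Give each vertex two further consecutive generators $\bar\eta_v,\eta_v$, and put

$$a_{uv}=\bar\theta_u\bigl((1+z_1)\theta_u-\theta_v\bigr)\,\bar\eta_v\eta_v .$$

Use the factor $1+a_{uv}+a_{vu}$ for each edge $uv$. A contributing term has one outgoing and one incoming arc at every vertex, and uses each edge at most once. It is therefore an oriented cycle cover. By (4), it contributes

$$\prod_{\text{cycles }C}\bigl((1+z_1)^{|C|}-1\bigr).$$

This polynomial has nonnegative coefficients, and its lowest degree is the number of cycles. So the value of the system determines the minimum size of a cycle cover. Its coefficient of $z_1$ is $2n$ times the number of Hamiltonian cycles. For Hamiltonian Path, add a universal vertex, which raises the treedepth by one.

**Connected solutions.** Test the empty solution separately, and try every vertex $r$ as a member of the solution. Bits select a set $X\ni r$, and the exponent of $z_1$ records $|X|$.

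Apply Lemma 11 with roots $\{r\}\cup(V\setminus X)$ and with both orientations of each edge of $G[X]$ as arcs. Then $X$ contributes the number of spanning trees of $G[X]$, which is positive exactly when $G[X]$ is connected. Further $0/1$-valued factors impose the remaining condition:

- for Steiner Tree, $X$ contains the terminals;
- for Connected Vertex Cover, $X$ covers every edge;
- for Connected Odd Cycle Transversal, a second bit per vertex properly colours $G-X$.

All contributions are nonnegative, so the value shows which sizes are feasible. With $r$ a fixed terminal, it counts Steiner trees of each size. For Odd Cycle Transversal, omit the reachability factors and their generators.

For Connected Dominating Set, use instead the single root $r$, and an arc $uv$ whenever $uv\in E(G)$ and $v\in X$. Every vertex reaches $r$ exactly when $X$ is connected and dominating.

**Feedback Vertex Set.** Bits select sets $Y_0\subseteq Y$. Apply Lemma 11 with roots $Y_0\cup(V\setminus Y)$ and both orientations of the edges of $G[Y]$. This tests whether $Y_0$ meets every component of $G[Y]$.

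Let the exponents of $z_1$ and $z_2$ record $|Y|$ and $|Y_0|+|E(G[Y])|$. In any graph, the number of edges plus the number of components is at least the number of vertices, with equality exactly for forests. So $G$ has an induced forest on $j$ vertices exactly when the coefficient of $z_1^jz_2^j$ is positive. ∎

### 5.2 Proof of Theorem 4

A *$\kappa$-partition* of $G$ divides $V(G)$ into connected classes $V_i$, each a union of at most $\kappa$ cliques. Contracting the classes gives the *quotient graph*. We use the following published facts about intersection graphs of similarly sized fat objects.

- **(G1)** A $\kappa$-partition whose quotient has maximum degree at most $\Delta$, for constants $\kappa$ and $\Delta$, can be computed from the graph in polynomial time [4].
- **(G2)** For such a partition, the quotient with weights $\log(1+|V_i|)$ has weighted treedepth $O(n^{1-1/d})$ [12, Theorem 1].
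- **(G3)** A minimal Steiner Tree solution has at most $\kappa^2(\Delta+1)$ nonterminals in each class [4].
- **(G4)** Given a representation, Cycle Cover reduces in polynomial time, with the same budget, to Cycle Cover on an induced subgraph of treedepth $O(n^{1-1/d})$ [12, §5].

The claims for Cycle Cover and Hamiltonian Cycle follow from (G4) and Theorem 3.

**Short descriptions.** For each of the other problems, the intersection of a solution $X$ with a class can be specified by listing $O(1)$ vertices. For Steiner Tree this is (G3). For the three deletion problems, each clique has at most two vertices outside $X$.

For Connected Dominating Set, partition each class into at most $\kappa$ cliques. Each clique $C$ has edges to fewer than $\delta=\kappa(\Delta+1)$ other cliques. Suppose that $X$ is a connected dominating set with $|X\cap C|>2\delta$. Replace $X\cap C$ by one vertex of $C$ together with, for each neighbouring clique, both ends of one edge joining it to $C$.

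The new vertices form a connected set that meets $C$ and all its neighbouring cliques. So the resulting set is still connected and dominating, and it is smaller. A minimum solution therefore has $O(1)$ vertices in each class.

**The system.** Let $n_i$ be the total size of $V_i$ and its neighbouring classes. Give class $i$ a label of $O(\log(1+n_i))$ bits. The label holds the lists for all these classes, with any colours or root marks on the listed vertices.

A factor for each quotient edge checks that the two labels agree. A factor for each class checks domination, covering or colouring at the vertices of that class. Vertex and edge counts are sums over classes and quotient edges, so they can be recorded as before.

For any vertex set $X$, the graph $G[X\cap V_i]$ has at most $\kappa$ components. Give each class $\kappa$ *ports* to represent these components, in a canonical order. For Feedback Vertex Set, use the components of $G[Y\cap V_i]$ instead.

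Apply Lemma 11 to the ports. Two ports are joined in both directions when their components are adjacent. The roots are the unused ports and the ports whose component contains $r$, or a vertex of $Y_0$ for Feedback Vertex Set. This tests the same connectivity conditions as in Section 5.1.

Class $i$ owns $O(\log(1+n_i))$ variables, and every factor involves one class or two adjacent classes. So $\mathrm{td}(\Gamma)$ is at most a constant times the weighted treedepth of the quotient under the weights $\log(1+n_i)$.

To bound this, we use the duplication device of [4]. Duplicate objects of $V_i$ until the class has $n_i$ members. The partition remains a $\kappa$-partition with the same quotient, and there are at most $(\Delta+1)n$ objects. By (G2), $\mathrm{td}(\Gamma)=O(n^{1-1/d})$. Theorem 10 completes the proof. ∎
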